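# Unitary representations of complex groups come from quantized nilpotent covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the annihilator of every irreducible unitary representation of a complex semisimple group is the kernel of a quantization of a nilpotent cover. Consequently, every irreducible unitary representation attached to a rigid nilpotent orbit is unipotent, and every spherical one is irreducibly induced from a unipotent representation twisted by a character. We also prove the W-dimension conjecture of Losev, Mason-Brown and Matvieievskyi. The proof of the main theorem is uniform in the type of the group.

## 1. Introduction

Let $G$ be a connected complex semisimple group and $U=U(\mathfrak g)$. The Harish-Chandra bimodule of an irreducible unitary representation $\pi$ has a primitive left annihilator $I\subset U$. The associated variety of $I$ is the closure of a nilpotent orbit $\mathbb O\subset\mathfrak g^*$.

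We recall the construction of Losev, Mason-Brown and Matvieievskyi [LMM, §§2.4, 7.3, 8.1]. Every finite equivariant cover $\widetilde{\mathbb O}$ of $\mathbb O$ is birationally induced from a birationally rigid cover $\widetilde{\mathbb O}_L$ for a Levi subgroup $L$. Let $\mathcal A_L$ be the canonical quantization of $\mathbb C[\widetilde{\mathbb O}_L]$, and let $\gamma_0(\widetilde{\mathbb O}_L)$ be its infinitesimal character. The Hamiltonian quantizations of $\mathbb C[\widetilde{\mathbb O}]$ are exactly the algebras
$$\mathcal A_\lambda=\operatorname{Ind}_L^G(\mathcal A_L\otimes\lambda),\qquad \lambda\in(\mathfrak l/[\mathfrak l,\mathfrak l])^*.$$
These are the algebras that the orbit method attaches to covers of coadjoint orbits [LMM, §7.8]. Put $I_\lambda(\widetilde{\mathbb O})=\ker(U\to\mathcal A_\lambda)$. An irreducible representation is *unipotent* if both of its annihilators equal some $I_0(\widetilde{\mathbb O})$.

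**Previous results.** Vogan's program [V3] asks that unipotent representations be unitary and that they generate the unitary dual.

- Unitarity was proved in [LMM] for linear classical groups, and by Davis and Mason-Brown [DM] in general. Exhaustion is left open in [LMM, §1.2] and conjectured in [DM, §1.2].
- The unitary dual has been classified for classical groups [V2, Ba], spin groups [WZ] and rank two [Du]. An algorithm decides the unitarity of any given representation [ALTV].
- In general, $I$ is completely prime [V1]. It is conjectured in [LMM, §6.3] that $I$ has *W-dimension one*, meaning that it comes from a one-dimensional module over a finite W-algebra.
- In classical types, every ideal of W-dimension one is some $I_\lambda(\widetilde{\mathbb O})$ [To]. This fails in exceptional types, where six rigid orbits carry additional ideals [Pr].

**Theorem A.** *Let $\pi$ be an irreducible unitary representation of $G$.*

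1. *The ideal $I$ has W-dimension one.*
2. *There are a cover $\widetilde{\mathbb O}$ of $\mathbb O$ and a parameter $\lambda$ such that $I=I_\lambda(\widetilde{\mathbb O})$ and $\mathcal A_\lambda/(U/I)$ is supported on $\partial\mathbb O$.*

**Theorem B.** *Let $L$ be the Levi subgroup attached to this cover.*

1. *The left infinitesimal character of $\pi$ is $\gamma_0(\widetilde{\mathbb O}_L)+\lambda$. If $L=G$, then $\pi$ is unipotent.*
2. *For a rigid orbit $\mathbb O$, the irreducible unitary representations with associated variety $\overline{\mathbb O}$ are exactly the unipotent ones. They are parametrized by the irreducible representations of $\pi_1^G(\mathbb O)$.*
3. *If $\pi$ is spherical, it is the full induced representation of a spherical unipotent representation of $L$ twisted by a possibly nonunitary character. Its $K$-types are those of $\mathbb C[\widetilde{\mathbb O}]$.*

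Thus exhaustion holds for all annihilators, for all rigid orbits, and for the spherical unitary dual. We do not determine which $\lambda$ occur. When $\pi$ is nonspherical and $L\ne G$, we identify its annihilator but do not realize $\pi$ as an induced representation.

**Method.** Part (1) of Theorem A gives a quantization of $\widetilde{\mathbb O}$, which must then be extended across the boundary orbits of codimension two. If it does not extend, the free module over a slice algebra has a nontrivial algebraic deformation, and this deformation acquires a singular point in a limit (§6). Unitarity makes the free module "positive" (§4), and positivity survives deformation (§5). Near the singular point this contradicts a computation in the Weyl algebra (§7).

## 2. Algebraic preliminaries

Put $A=U/I$ and give $\mathfrak g$ degree $2$. For a filtered algebra write $A_h=\bigoplus h^jA_{\le j}$. Bars denote symbols or reductions. We use three known facts.

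**(F1)** [Lo, §§2.3–2.5, 3.3–3.4; LMM, §3.5]. Let $\chi\in\overline{\mathbb O}$, with W-algebra $\mathcal W$. The completion $U_h^\wedge$ at $\chi$ contains a formal Weyl algebra $\mathbb A$. Its generators $z_j$ come in mutually commuting pairs $(z,z')$ with $[z,z']=h^2$. For any good algebra filtration on $A$,
$$A_h^\wedge=\mathbb A\,\widehat\otimes\,B_h^\wedge,\qquad B=\mathcal W/I_\dagger,$$
compatibly with Kazhdan gradings. Here $\operatorname{gr}B$ is the restriction of $\operatorname{gr}A$ to the Slodowy slice. Completion at a point is exact. If $\chi\in\mathbb O$, then $B$ is a product of matrix algebras of a common size, which is the W-dimension of $I$.

**(F2)** [LMM, §3.5]. If the W-dimension is one, there are a cover $\widetilde{\mathbb O}$ and a $G$-stable good algebra filtration with $\operatorname{gr}A\subset\mathbb C[\widetilde{\mathbb O}]$. It is restricted from $(A_\dagger)^\dagger$. The generic multiplicities agree, so the quotient is supported on $\partial\mathbb O$. Commutators lower degree by two, since a biderivation killing $\mathfrak g$ vanishes on $\widetilde{\mathbb O}$.

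**(F3)** [LMM, §§4.3, 7.5]. The variety $\operatorname{Spec}\mathbb C[\widetilde{\mathbb O}]$ is Cohen–Macaulay. The preimage in it of the Slodowy slice to a codimension two orbit is a disjoint union of surfaces $\mathbb C^2/\Gamma$. Here $\Gamma\subset SL_2$ is finite, and the grading comes from positive weights on $\mathbb C^2$.

## 3. Localized vectors and W-dimension

Let $X\in\mathfrak g$ act on smooth vectors by $\frac12(d\pi(X)-i\,d\pi(iX))$. This is the left action of $U$. For $a,b\in U$, formal adjoints satisfy
$$[a,b^*]=0,\qquad \|a^*v\|=\|av\|,\qquad \|av\|^n\le\|a^nv\|\,\|v\|^{n-1}.\tag{1}$$
The first identity implies the second. The third follows from log-convexity: $\|a^nv\|^2=\langle a^*a^nv,a^{n-1}v\rangle\le\|a^{n+1}v\|\|a^{n-1}v\|$. This is the mechanism behind Vogan's complete primeness theorem. We apply it to microlocalized vectors, in the spirit of [NV].

### Asymptotic vectors

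Let $h\in(0,1)$ tend to $0$ along a fixed ultrafilter. A family of numbers is *moderate* if it is $O(h^{-N})$ for some $N$, and *negligible* if it is $O(h^N)$ for all $N$. Moderate families modulo negligible ones form Robinson's field $\mathbb K$, whose real part is ordered.

Let $\mathcal M$ consist of families of smooth vectors $v_h$ with $\|uv_h\|$ moderate for all $u\in U$, modulo families of negligible norm. It is a positive definite Hermitian space over $\mathbb K$ on which (1) holds. Write $a\lesssim b$ if $a\le h^{-\varepsilon}b$ for every real $\varepsilon>0$. An operator $a$ is *bounded* if $\|av\|\lesssim\|v\|$ for all $v$. An estimate valid for every $h$-dependent choice of a parameter is automatically uniform in that parameter.

Fix a basis $X_i$ of $\mathfrak g$. For a bounded family $\xi\in\mathfrak g^*$ put
$$Y_i=h^2X_i-\xi(X_i),\qquad \Lambda_\xi=\sum Y_i^*Y_i .$$
The operator $\Lambda_\xi$ is elliptic, hence essentially self-adjoint [NS]. By admissibility it has compact resolvent, and its eigenvectors are smooth. Let $\mathcal M_\xi[r,r']$ denote the classes of moderate families in its spectral subspace for $[r,r']$.

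**Lemma 1.** *For $r\le\frac12$, every polynomial in the $Y_i,Y_i^*$ maps $\mathcal M_\xi[0,r]$ into $\mathcal M_\xi[0,r+h]$.*

*Proof.* Let $v$ be a unit vector with spectrum in $[0,1]$. Put $M_n^2=\sum\|wv\|^2$, summed over the words $w$ of length $n$ in the $Y_i$. Reordering words gives
$$M_n^2\le\langle\Lambda_\xi^nv,v\rangle+C_nM_n(M_{n-1}+M_{n-2}).$$
So $M_n=O(1)$. For a polynomial $a$ with bounded coefficients, $(\operatorname{ad}\Lambda_\xi)^na$ therefore has norm $O(h^{2n})$ on these vectors.

If $\Lambda_1\ge r+h$ and $\Lambda_2\le r$, the formula $X=\int_0^\infty e^{-s\Lambda_1}(\Lambda_1X-X\Lambda_2)e^{s\Lambda_2}ds$ gives $\|X\|\le h^{-1}\|\Lambda_1X-X\Lambda_2\|$. Applying this $n$ times, we get $\|1_{(r+h,\infty)}(\Lambda_\xi)\,a\,1_{[0,r]}(\Lambda_\xi)\|=O(h^n)$. ∎

For $0\le\delta_0<\frac1{10}$ put
$$\mathcal V(\xi,\delta_0)=\bigcup_{\delta>\delta_0}\mathcal M_\xi[0,h^{2\delta}].$$
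By Lemma 1 and Chebyshev's inequality, $v$ belongs to this space if and only if, for some $\delta>\delta_0$,
$$\|wv\|\lesssim h^{\delta|w|}\|v\|\quad\text{for all words $w$ in the }Y_i.\tag{2}$$

Call an operator on this space *holomorphic* if, on each $\mathcal M_\xi[0,h^{2\delta}]$, it can be approximated to every order $h^N$ by elements of $U\otimes\mathbb K$. Sequences that are Cauchy in this sense converge, by diagonal truncation. Both (1) and Lemma 1 extend to holomorphic operators.

By (2), the completion $U_h^\wedge$ at $\chi$ acts on $\mathcal V(\chi,0)$ by bounded holomorphic operators. The same holds for $A_h^\wedge$, for any good algebra filtration. Indeed, good filtrations are commensurable, so all elements have norm at most $h^{-C}$ for a single $C$. Applying (1) to their powers shows that they are bounded.

**Lemma 2.** *If $\chi\in\mathbb O$, then $\mathcal V(\chi,0)\ne0$.*

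*Proof.* Use the real pairing $\langle\xi,Z\rangle=2\operatorname{Im}\xi(Z)$. For $\psi\in C_c^\infty(\mathfrak g)$ put $\pi_h(\psi)=\int\psi(Z)\pi(\exp h^2Z)\,dZ$. The asymptotic expansion of the character [BV, SV] gives
$$h^{2\dim_{\mathbb C}\mathbb O}\operatorname{tr}\pi_h(\psi)\longrightarrow \text{const}\cdot\int_{\mathbb O}\widehat\psi ,$$
with a nonzero constant. Apply this to $\pi_h(\psi)^*\pi_h(\psi)$ and $\pi_h(\psi)^*\Lambda_\chi\pi_h(\psi)$, whose test functions converge in $C_c^\infty$. We obtain
$$\limsup\min\operatorname{spec}\Lambda_\chi\le \int_{\mathbb O}|\xi-\chi|^2|\widehat\psi|^2\Big/\int_{\mathbb O}|\widehat\psi|^2 .$$
The right side can be made arbitrarily small. So the lowest eigenvalue tends to zero.

Let $v_h$ be a lowest unit eigenvector, and put
$$F(Z)=\psi(Z/h)\pi(\exp Z)v_h,\qquad \widehat F(\xi)=\int e^{-i\langle\xi,Z\rangle/h^2}F(Z)\,dZ .$$
Relative to $\|F\|_{L^2}$, we have $h^2(d\pi(X)-\partial_X)F=O(h)$ and $(h^2d\pi(X)-i\langle\chi,X\rangle)F=o(1)$. By Plancherel, there is $\xi=\chi+o(1)$ such that $v=\widehat F(\xi)$ is nonzero and $\langle\Lambda_\xi v,v\rangle=O(h^2)\|v\|^2$.

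Since $Iv=0$, every element of $\operatorname{gr}I$ is $O(h)$ at $\xi$. By the Nullstellensatz, $\xi$ is within $h^\delta$ of $\mathbb O$ for some $\delta>0$. Translating $v$ by an element of $G$ near $1$ gives $\min\operatorname{spec}\Lambda_\chi=O(h^{2\delta})$. ∎

**Proof of Theorem A(1).** Take $\chi\in\mathbb O$. The algebra $B\subset A_h^\wedge[h^{-1}]$ acts unitally on $\mathcal V(\chi,0)\ne0$. By (1), its nilpotent elements act by zero. A product of matrix algebras of size greater than one is generated by nilpotent elements. So the size is one. ∎

From now on $A$ carries the filtration (F2).

## 4. Positive projective modules

Suppose a ring acts on a Hermitian space $\mathcal E$ and satisfies (1). Let $P$ be a finitely generated projective right module, with dual $P^\vee$. Define a Hermitian form on $P\otimes\mathcal E\otimes P^\vee$ by
$$\langle\!\langle a\otimes v\otimes q,\ a'\otimes v'\otimes q'\rangle\!\rangle=\langle (q'a)v,\ (qa')v'\rangle .$$
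Call $P$ *positive on $\mathcal E$* if this form is positive semidefinite.

Replacing $a$ by $ab$ has the same effect as replacing $v$ by $bv$. Replacing $q$ by $bq$ has the same effect as replacing $v$ by $b^*v$. So positivity can be tested on generators $a_i$ of $P$ and $q_i$ of $P^\vee$, $1\le i\le n$. With $c_{li}=q_la_i$, it means that $T\ge0$ on $\mathcal E^{n\times n}$, where
$$(Tv)_{kl}=\sum_{i,j}c_{jk}^*c_{li}v_{ij}.\tag{3}$$
The free module of rank one is positive.

The Weyl algebra $A_1=\mathbb C[\zeta,\partial_\zeta]$ acts on the Schwartz space $\mathcal S(\mathbb C)$ and satisfies (1). The Fock space $\mathcal F=\mathbb C[\zeta,\bar\zeta]e^{-|\zeta|^2}$ is dense in $\mathcal S(\mathbb C)$.

**Lemma 3.** *A rank one projective $A_1$-module that is positive on $\mathcal F$ is free.*

*Proof.* The module $P$ is positive on $\mathcal S(\mathbb C)$ by density. As in [CH], realize $P$ and $P^\vee$ inside the principal ideal domain $\mathbb C(\zeta)[\partial_\zeta]$, with the pairing given by multiplication. Both then contain a common nonzero polynomial $f$.

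Let $a\in P$, $q\in P^\vee$, $v\in\mathcal S(\mathbb C)$ and $w\in C_c^\infty(\{f\ne0\})$. The pairing of $a\otimes v\otimes q$ with $f\otimes w\otimes f$ is $\langle q^*av,|f|^2w\rangle$. The latter tensor has norm $\||f|^2w\|$. By Cauchy–Schwarz, $q^*av\in L^2(\mathbb C)$.

Take $v$ locally equal to $p_1\overline{p_2}$, with $p_i\in\mathbb C[\zeta]$. Then the rational function $(ap_1)(q^tp_2)$ is locally square integrable, where $q^t$ is the formal transpose. Hence it has no poles.

Rescale $P$ and $P^\vee$ by mutually inverse rational functions so that $P\cdot\mathbb C[\zeta]$ generates the fractional ideal $\mathbb C[\zeta]$. Now $P$ and $(P^\vee)^t$ both preserve $\mathbb C[\zeta]$, so $P,P^\vee\subset A_1$. Projectivity gives $1\in PP^\vee\subset P$. Thus $P=A_1$. ∎

## 5. Positivity survives deformation

Fix $\mathcal V=\mathcal V(\xi,\delta_0)$. Let $\delta>\delta_0$ and $\rho=h^{2\delta}$, and let $\Pi$ project onto $\mathcal M_\xi[0,\rho]$. We use the same notation for tuples of vectors. We first prove a decay estimate of Agmon type.

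**Lemma 4.** *Let $H$ be a symmetric matrix of polynomials in bounded holomorphic operators and their adjoints. Suppose $H\ge2\gamma$ on $\mathcal M_\xi[\rho^2,\rho]$, where $\rho,\gamma\ge h^{1/10}$. If $w\in\mathcal M_\xi[0,\rho]$, $\mu\le\gamma$, and $f=\Pi(H-\mu)w\in\mathcal M_\xi[0,\rho^2]$, then $w\in\mathcal M_\xi[0,\rho/2]$ and $(H-\mu)w=f$.*

*Proof.* Let $w_j$ be the part of $w$ with spectrum above $\rho^2+jh$. Pair the equation with $w_j$. By Lemma 1,
$$\gamma\|w_j\|^2\le|\langle H(w_{j-1}-w_j),w_j\rangle|\le h^{-1/20}\|w_{j-1}-w_j\|\,\|w_j\| .$$
Hence $\|w_j\|^2\le(1-h^{1/3})\|w_{j-1}\|^2$, with an error that is negligible uniformly in $j$. After $\lceil h^{-1/2}\rceil$ steps, $w_j$ is negligible. Lemma 1 then allows us to remove $\Pi$. ∎

Suppose the Weyl generators $z_j$ act on $\mathcal V$ by bounded holomorphic operators. For each pair $(z,z')$ form the two operators $z+z'^*$ and $z'-z^*$. Denote these operators by $\alpha_j$. They commute, and $[\alpha_i,\alpha_j^*]=2h^2\delta_{ij}$. Let $\mathcal V^0$ be their common kernel.

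Assume that we also have the following data.

**(H1)** A Noetherian ring $\mathcal R$ with central elements $t,t'$, such that $\mathcal R/t$ is commutative, and matrices $c,d\in M_n(\mathcal R)$ with
$$cdc=t'c,\qquad c_{ij}\equiv g_ig_j\pmod t .$$
Here $g_1,g_2\in\mathcal R$ are nonzerodivisors modulo $t$, and $g_i=0$ for $i>2$. The matrix $c$ has rank one in the following sense: for $m=1,2$, a row vector killing the $m$th column kills $c$, and a column vector killing the $m$th row kills $c$.

**(H2)** For each $\sigma\in[0,1]$, an action of $\mathcal R$ on $\mathcal V$ by bounded holomorphic operators commuting with the $z_j$. The parameter $\sigma$ may depend on $h$, and the polynomial approximants can be chosen continuous in $\sigma$. The elements $t,t'$ act by positive scalars with $t\le h^\kappa$ and $t'\ge h^{K}$, for fixed $0<\kappa\le1$ and $K$.

**(H3)** An integer $N$ such that, for all unit vectors $v\in\mathcal V$,
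$$\|Y_iv\|^N\lesssim\|g_1v\|+\|g_2v\|+\sum\|z_jv\|+h^\kappa .$$

Let $T_\sigma$ be the operator (3).

**Proposition 5.** *There is $\delta_*>0$, depending only on the data (H1), $N$ and $\kappa$, with the following property. If $\delta_0<\delta<\delta_*$ and $T_0\ge0$ on $\mathcal V^0$, then $T_1\ge0$ on $\mathcal V^0\cap\mathcal M_\xi[0,\rho^3]$.*

*Proof.* **Constraints on the range of $T$.** Let $m\in\{1,2\}$. Apply Artin–Rees for $t$ to the submodule of $\mathcal R/\mathcal Rc_{mm}$ generated by $c_{lm}$. It gives a relation $s\,c_{lm}=s'c_{mm}$ with $s\equiv g_m^M$ modulo $t$, for some large $M$. Then $s'\equiv g_m^{M-1}g_l$. So there are rows $r$ with
$$rc=0,\qquad r\equiv g_m^{M-1}(g_me_l-g_le_m)\pmod t,$$
where $e_l$ is the standard basis. Similarly there are columns $r'$ with the same reductions and $cr'=0$. Add the rows of $t'-cd$ and the columns of $t'-dc$ to these lists.

Let $\Psi v$ be the tuple of all the vectors $\sum_l r_lv_{kl}$ and $\sum_k r_k'^*v_{kl}$. Then $\Psi T=0$. Applying $cd$ in the second index and $(dc)^*$ in the first gives
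$$t'^2v=TD'v+D''\Psi v$$
with $D',D''$ bounded. Pairing with $v$ yields
$$t'^2\|v\|\lesssim\|Tv\|+\|\Psi v\|.\tag{4}$$

**Ellipticity.** Put
$$H=T+\Psi^*\Psi+\sum\alpha_j^*\alpha_j,\qquad \Phi v=\sum g_j^*g_iv_{ij}.$$
For a unit vector $v$ put $E=\|\Phi v\|^2+\|\Psi v\|^2+\sum\|\alpha_jv\|^2$. Since $T\equiv\Phi^*\Phi$ modulo $t$, we have $|\langle Hv,v\rangle-E|\lesssim h^\kappa$.

Write $|g_m|^2=g_m^*g_m$ and $|g|^2=|g_1|^2+|g_2|^2$. Modulo $t$ and bounded multiples of $\Psi v$,
$$|g_m|^{2M}v_{kl}\equiv|g_m|^{2M-2}g_k^*g_lv_{mm},\qquad\text{hence}\qquad |g_m|^{2M}|g|^4v_{kl}\equiv|g_m|^{2M}g_k^*g_l\,\Phi v .$$
Pairing with $v_{kl}$ gives $\|g_m^{M+2}v\|^2\lesssim E^{1/2}+h^\kappa$. Also $\|z_jv\|\lesssim E^{1/2}+h$.

If $v\in\mathcal M_\xi[\rho^2,\rho]$, then (1) and (H3) give $\rho^C\lesssim E+h^\kappa$, where $C$ depends only on $M$ and $N$. So for small $\delta$, Lemma 4 applies with $\gamma=\rho^{C+1}$.

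**A spectral gap.** Represent $\Pi H_\sigma\Pi$, for each $h$, by a finite Hermitian matrix depending continuously on $\sigma$. Let $\mu(\sigma)$ be its lowest eigenvalue.

Suppose $\mu=\mu(\sigma)\le\gamma$, with unit eigenvector $w$. By Lemma 4, $Hw=\mu w$ and $\alpha_jw\in\mathcal M_\xi[0,\rho]$. But $H\alpha_jw=(\mu-2h^2)\alpha_jw$. Hence $w\in\mathcal V^0$ and $(T+\Psi^*\Psi)w=\mu w$.

The vectors $Tw$ and $\Psi^*\Psi w$ are orthogonal. So $\|Tw\|\le|\mu|$ and $\|\Psi w\|^2\le|\mu|$. By (4), there is $K'$, independent of $\sigma$, such that $\mu(\sigma)\notin[-h^{K'},h^{K'}]$.

If $\mu(0)$ were negative, its eigenvector would lie in $\mathcal V^0$ and contradict $T_0\ge0$. So $\mu(0)>h^{K'}$. The intermediate value theorem, applied for each $h$, gives $\mu(1)>h^{K'}$.

**Conclusion.** Set $\sigma=1$ and take $v\in\mathcal V^0\cap\mathcal M_\xi[0,\rho^3]$. By the gap, $\Pi Hw=Tv$ has a solution $w\in\mathcal M_\xi[0,\rho]$. By Lemma 4, $Hw=Tv$. Then $(H+2h^2)\alpha_jw=0$, so $w\in\mathcal V^0$. Now $\Psi^*\Psi w=T(v-w)$, and both sides vanish by orthogonality. Therefore
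$$\langle Tv,v\rangle=\langle w,Tv\rangle=\langle w,Hw\rangle\ge0.\qquad ∎$$

## 6. A function that does not lift produces a singular limit

This section is purely algebraic. Let $\chi$ lie in a codimension two orbit in $\overline{\mathbb O}$, and let $B$ be its slice algebra. Let $\Sigma$ be the surface in (F3), and let $\Sigma^\times$ be the complement of its vertices. Then $R=\operatorname{gr}B$ has finite codimension in $S=\mathbb C[\Sigma]$.

Choose $g_1,g_2\in R_m$ without common zeros on $\Sigma^\times$, with $m$ so large that $R_j=S_j$ for $j\ge m$. Fix lifts $\tilde g_i\in B$. Let $D_1,D_2\subset D$ be the microlocalizations of $B$. They are complete filtered rings with associated graded rings $S[g_1^{-1}]$, $S[g_2^{-1}]$ and $S[(g_1g_2)^{-1}]$.

We have $S[g_1^{-1}]\cap S[g_2^{-1}]=S$, and $H^1(\Sigma^\times,\mathcal O)$ lies in negative degrees. Therefore
$$D_{1,<0}\cap D_{2,<0}=0,\qquad D=D_1+D_2+D_{<0}.\tag{5}$$

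For a commutative algebra $k$, a subscript $k$ denotes extension of scalars, completed in the degree filtration. An *elliptic module* over $k$ consists of a cocycle $\theta\in1+D_{k,<0}$ and finitely generated right and left $B_k$-modules
$$P\subset D_{1,k}\cap\theta D_{2,k},\qquad Q\subset D_{1,k}\cap D_{2,k}\theta^{-1}.$$
We require that $QP\subset B_k$, that $1\in PQ$, and that $\operatorname{gr}P$ and $\operatorname{gr}Q$ contain $S_j\otimes k$ for large $j$. Then $P$ is projective with dual $Q$. A *gauge change* by $\phi_i\in1+D_{i,k,<0}$ replaces these data by $(\phi_1\theta\phi_2,\ \phi_1P,\ Q\phi_1^{-1})$.

Suppose $a_i\in P$ and $q_i\in Q$ have symbol $g_i^N$, for $i=1,2$. After a gauge change, $a_1=\tilde g_1^N$ and $a_2=\theta\tilde g_2^N$. Then, for $a\in P$ and $q\in Q$,
$$a=\tilde g_1^N(q_1a_1)^{-1}(q_1a),\qquad q=(qa_1)\tilde g_1^{-N},\qquad \theta=a_2\tilde g_2^{-N}.\tag{6}$$
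Similar formulas with index $2$ give $\theta^{-1}a$ and $q\theta$. So all the data are expressed through the products $qa\in B_k$.

**Lemma 6.** *Suppose $\operatorname{gr}(D_1\cap D_2)\ne S$. Then there is an elliptic module over a smooth connected affine curve $C$ that specializes to $P=B$ at one point and has the following property. At some point at infinity of $C$, with local parameter $\tau$, its cocycle is not gauge equivalent over $F=\mathbb C\{\tau\}[\tau^{-1}]$ to a cocycle defined over $\mathbb C\{\tau\}$.*

*Proof.* **A formal family.** Choose a homogeneous $f\in S$ that does not lift to $D_1\cap D_2$. By (5) it has lifts $f_i\in D_i$ with $f_2-f_1\in D_{<0}$. This difference is not in $D_{1,<0}+D_{2,<0}$.

Using (5) at each order in a formal variable $u$, choose $\psi_i\in1+uf_i+u^2D_i[[u]]$ such that
$$\theta=\psi_1^{-1}\psi_2\in1+u(f_2-f_1)+u^2D_{<0}[[u]].$$

Every $b\in B_{\le m}$ extends to an element $a\in\psi_1^{-1}B[[u]]$ with $a\in b+uD_{<m}[[u]]$. Indeed, suppose this holds below order $u^n$. Since $\theta^{-1}a\in D_2[[u]]$, the coefficient of $u^n$ lies in $D_1\cap(D_2+D_{<m})$. While its degree is at least $m$, its symbol lies in $R$. It can thus be removed by subtracting an element of $\psi_1^{-1}u^nB$.

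Extend $\tilde g_1,\tilde g_2,1$ in this way to $a_1,a_2,a_3$. Symmetrically, extend them to $q_1,q_2,q_3\in B[[u]]\psi_1$. Then $q_ja_i\in B_{\le2m}[[u]]$.

For large $N$ there are $d_{ij}\in B_{\le N}[[u]]$ with $\sum a_id_{ij}q_j=1$. To see this, note that the leading error at each order lies in $B_{\le N+2m}$. Its terms of degree above $N$ are removed using indices $i,j\le2$, because $(g_1,g_2)^2R$ contains all large degrees. The remainder is removed using $d_{33}$.

**Algebraization.** Let $k\subset\mathbb C[[u]]$ be generated by the finitely many coefficients of the $q_ja_i$ and $d_{ij}$ in a basis of $B$. By (6), after a gauge change, $P=\sum a_iB_k$ and $Q=\sum B_kq_j$ form an elliptic module over $k$. Its cocycle equals $1$ at $u=0$. By (5) and the choice of $f$, it is not gauge trivial.

By completeness there is a largest $j$ such that $\theta$ can be gauged into $1+D_{k,\le-j}$. Its symbol then defines a nonzero class
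$$\omega\in H^1(\Sigma^\times,\mathcal O)_{-j}\otimes k .$$
Since $S$ has no negative degrees, a gauge change between two cocycles in $1+D_{\le-j}$ has both factors in $1+D_{\le-j}$. So $\omega$ is gauge invariant after any base change. It vanishes at $u=0$ and is therefore nonconstant.

Choose a smooth connected affine curve mapping to the irreducible variety $\operatorname{Spec}k$, passing through $u=0$, on which $\omega$ is nonconstant. Choose a point at infinity where $\omega$ has a pole.

Suppose an equivalent cocycle were defined over $\mathbb C\{\tau\}$. Its earlier obstruction classes would vanish over $F$, hence over $\mathbb C\{\tau\}$. It could then be gauged into $1+D_{\le-j}$ over $\mathbb C\{\tau\}$, and $\omega$ would have no pole. ∎

Now consider this elliptic module over $F$. For rational $s\ge0$, pass to a finite extension of $F$ containing $\nu=\tau^s$, with ring of integers $\mathfrak o$. Put
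$$D^s=\Big\{\sum_{j\le j_0}\nu^jx_j:\ j_0\in\mathbb Z,\ x_j\in D_{\le j}\otimes\mathfrak o\Big\}.$$
Define $B^s,P^s,Q^s$ by extending scalars and intersecting with $D^s$. Thus $B^s$ is the specialization of $B_h\otimes\mathfrak o$ at $h=\nu$. If $s>0$, the reduction of $B^s$ is $R$, and the reduction of $D^s$ is $S[(g_1g_2)^{-1}]$ completed toward degree $-\infty$.

The next argument is modelled on Langton's semistable reduction.

**Lemma 7.** *There are $s>0$, an integer $N$ and a gauge with the following properties.*

1. *The modules $P^s,Q^s$ are finitely generated lattices. For $i=1,2$ they contain elements $\nu^{Nm}a_i$ and $\nu^{Nm}q_i$, where $a_i,q_i$ have symbol $g_i^N$.*
2. *The reduction $\bar P$ of $P^s$ embeds in $S$ with finite codimension, and the support of $S/\bar P$ contains a point $p\in\Sigma^\times$.*

*Proof.* Let $\ell$ bound the codimensions of $\operatorname{gr}P$ and $\operatorname{gr}Q$ in $S\otimes F$. Choose $N$ so large that $S_{\ge Nm}$ lies in $R_+^\ell S$, in $\operatorname{gr}P$ and in $\operatorname{gr}Q$. Fix a finite homogeneous generating set $\mathcal G$ of the $R$-module $S_{\ge Nm}$, containing $g_1^N$ and $g_2^N$.

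A *frame* is a choice over $F$ of elements $a_g\in P$ and $q_g\in Q$ with symbol $g$, for each $g\in\mathcal G$. Its *radius* is the least $s\ge0$ such that
$$\nu^{\deg g+\deg g'}q_{g'}a_g\in B^s\quad\text{for all }g,g'\in\mathcal G .$$
Radii are rational numbers with bounded denominators. Choose a frame of minimal radius $s$, and use the gauge (6), with $a_i,q_i$ the frame elements of symbol $g_i^N$.

Then $\theta\in1+D^s_{<0}$, so $s>0$ by Lemma 6. Also $\nu^{\deg g}a_g\in P^s$ and $\nu^{\deg g}q_g\in Q^s$. The elements $\nu^{Nm}a_1$ and $\nu^{Nm}q_1$ are units of $D^s$. Multiplication by them embeds $Q^s$ and $P^s$ in $B^s$. This proves (1) and shows that $Q^s=\operatorname{Hom}_{B^s}(P^s,B^s)$.

**The reduced cocycle is trivial.** The reduction of $(\nu^{2Nm}q_ja_i)_{i,j\le2}$ is a rank one matrix over $S$, with leading terms $g_j^Ng_i^N$. On each component of $\Sigma$, pull it back to the factorial ring $\mathbb C[\mathbb C^2]$. There it factors as $(q_j'a_i')$. Since $g_1,g_2$ are coprime, there is a unique such factorization in which $a_i'$ has leading term $g_i^N$. By uniqueness it descends to $S$.

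Put $\phi=a_1'/g_1^N$. Then $\phi\bar\theta=a_2'/g_2^N$, so $\phi$ trivializes $\bar\theta$. Multiplication by $\phi^{\pm1}$ embeds $\bar P$ and $\bar Q$ in $S$. Comparing ranks of filtered pieces shows that both have codimension at most $\ell$.

**Minimality forces a singular point.** Suppose $S/\bar P$ is supported at the vertices. The completion of $P^s$ at any point of $\Sigma^\times$ is then free, so its pairing with the completion of $Q^s$ is onto. Hence $S/\bar Q$ is also supported at the vertices. Both $\bar P$ and $\bar Q$ therefore contain $R_+^\ell S$, and so contain $\mathcal G$.

Lift $g\in\mathcal G$ to $P^s$. If the lift has degree above $\deg g$, its normalized symbol vanishes modulo the maximal ideal of $\mathfrak o$. Using the frame, remove that symbol without changing the reduction. Correct the symbol in degree $\deg g$ in the same way. We obtain $\hat a_g$ with symbol $g$ such that $\nu^{\deg g}\hat a_g$ reduces to exactly $g$. Construct $\hat q_g$ similarly.

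The Galois group over $F$ acts on reductions through the grading. It fixes $\bar\theta$ and hence $\phi$. So it preserves these conditions, and by averaging we may take $\hat a_g,\hat q_g$ to be defined over $F$.

The normalized products for this new frame reduce to the homogeneous elements $g'g$. All their lower-order coefficients therefore satisfy the defining valuation inequalities strictly. The new radius is less than $s$, a contradiction. ∎

## 7. Every function on the slice lifts

**Proposition 8.** *In the setting of §6, $\operatorname{gr}(D_1\cap D_2)=S$.*

*Proof.* Suppose not, and apply Lemmas 6 and 7. After replacing $\tau$ by a root, we may assume that $s$ is a positive integer and $\mathfrak o=\mathbb C\{\tau\}$. By (F1), $B$ acts on $\mathcal V_1=\mathcal V(\chi,0)$ and preserves $\mathcal V_1^0$.

**Step 1: transport positivity toward infinity.** We apply Proposition 5 twice, with $\delta_0=0$. In both cases (H3) holds, because a power of each $Y_i$ lies in the left ideal of $A_h^\wedge$ generated by $h$, the $z_j$, and any given powers of $h^m\tilde g_1$ and $h^m\tilde g_2$. Since $\delta$ can be arbitrarily small, the conclusion holds on all of $\mathcal V_1^0$.

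First take $\mathcal R=B_h\otimes\mathbb C[C]$, $t=h$ and $c=(h^{2m}q_ja_i)$, with the generators from Lemma 6. Condition (H1) follows from $1\in PQ$ and the invertibility of $a_1,a_2,q_1,q_2$ in the microlocalization. Follow a path in $C$ from the point where $P=B$ to a small positive value $\tau=\tau_0$. This shows that $P|_{\tau_0}$ is positive on $\mathcal V_1^0$.

Next take $\mathcal R=B_h\otimes_{\mathbb C[h]}\mathfrak o[\eta]$, where $h=\eta\nu$, and $t=\eta$. Use the elements $(\eta\nu)^{Nm}a_i$ and $(\eta\nu)^{Nm}q_i$ from Lemma 7, together with generators of $P^s$ and $Q^s$ multiplied by a large power of $\eta$. Condition (H1) holds with $t'$ a power of $\eta\tau$. Here we replace $\mathfrak o$ by the principal ideal domain of functions holomorphic near a small closed disc $|\tau|\le\tau_0$.

Fix $0<\epsilon<\frac12$ and let $\tau$ decrease from $\tau_0$ to $h^{(1-\epsilon)/s}$. Along this path $\eta\le h^\epsilon$. So $P$ is positive on $\mathcal V_1^0$ at
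$$\eta=h^\epsilon,\qquad \nu=h^{1-\epsilon},\qquad \tau=\nu^{1/s}\le h^{1/(2s)}.$$
We keep these values. The exponent $\epsilon$ will be chosen last.

**Step 2: localize at $p$.** A Kazhdan-homogeneous element $a\in A_h$ of degree $n$ can be written as
$$a=b+\sum u_jz_j+hu,\qquad b\in B_h\text{ of degree }n,\quad u_j,u\in A_h^\wedge.\tag{7}$$
The rule $a\mapsto\eta^n\bar b(p)$ defines an algebraic curve $\tilde\xi(\eta)$ in $\widetilde{\mathbb O}$. Let $\xi$ be its image in $\mathfrak g^*$.

Choose the basis $X_i$ homogeneous, and apply (7) to $h^2X_i-\chi(X_i)$. This gives elements $b_i$ of degrees $n_i$, with $b_i=0$ when $n_i\le0$. Put $b_i'=\eta^{-n_i}b_i-\bar b_i(p)\in B^s$. The operators $Y_i$ centred at $\xi$ satisfy
$$Y_i=\eta^{n_i}b_i'+\sum u_{ij}z_j+hu_i.\tag{8}$$

Put $\delta_0=\epsilon\max n_i$ and $\mathcal V_2=\mathcal V(\xi,\delta_0)$. By (2), $\mathcal V_2\subset\mathcal V_1$. The symbol of each $z_j$ vanishes along $\xi(\eta)$. Expanding $z_j$ at $\xi$ and using (8), we find that on $\mathcal M_\xi[0,h^{2\delta}]$
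$$\|z_jv\|\lesssim h^\delta\|v\|,\qquad \|b_i'v\|\lesssim h^{\delta-\delta_0}\|v\|.\tag{9}$$

The algebra $B^s$ is finite over the subalgebra generated by $\mathfrak o$ and the $b_i'$. As in §3, (1) then shows that it acts on $\mathcal V_2$ by bounded operators. By (9), this action extends to its completion at $(\tau,b_i')$.

That completion is a product indexed by finitely many points $p'\in\Sigma^\times$, including $p$. Denote its idempotents by $1_{p'}$. They are self-adjoint by (1). By the formal Darboux theorem, each factor is the Moyal algebra
$$\mathbb W=\mathbb C[[x,y,\tau]],\qquad [y,x]=\nu^2.$$

**Step 3: degenerate the local module.** By Lemma 7, the completion of $P^s$ at $p$ is $\tau$-torsion-free, and its reduction is a proper ideal $\mathfrak a\subset\mathbb C[[x,y]]$ of finite colength. Let $\mathfrak a_0$ be the ideal of lowest-degree forms of $\mathfrak a$.

Choose a graded Hilbert–Burch matrix $\mathbf m_0$ for $\mathfrak a_0$. It has size $(r+1)\times r$, with entries of degrees $e_j-d_i$. Lift it to a filtered presentation $\mathbf m$ of $\mathfrak a$, and then to a presentation $\mathbf m+\tau\mathbf m'$ of the completed module. Over the Moyal algebra $\mathcal R_p=\mathbb C[\sigma][[x,y,\tau]]$ put
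$$\mathbf m_\sigma=\big(\sigma^{d_i-e_j}\mathbf m_{ij}(\sigma x,\sigma y)\big)+\sigma\tau\mathbf m',\qquad P_\sigma=\operatorname{coker}\mathbf m_\sigma .$$

The maximal minors of $\bar{\mathbf m}_\sigma$ generate an ideal containing a power of $(x,y)$. By Hilbert–Burch, $P_\sigma$ is $\tau$-torsion-free and reduces to that ideal.

Let $E$ be the cokernel of the map dual to $\mathbf m_\sigma$. It is finite over $\mathbb C[\sigma][[\tau]]$. On each fibre of $E[\tau^{-1}]$ the commutator $[y,x]$ is a nonzero scalar. Taking traces shows that $E[\tau^{-1}]=0$. Thus $P_\sigma[\tau^{-1}]$ is projective.

The reduction of $\operatorname{Hom}(P_\sigma,\mathcal R_p)$ is an ideal of $\mathcal R_p/\tau$ with quotient $\ker(\tau|_E)$. So it too contains a power of $(x,y)$.

Choose elements of $P_\sigma$ and of its dual reducing to $x^n$ and $y^n$, for large $n$. Add generators of both modules multiplied by $\tau$. Their pairings satisfy (H1), with $t=\tau$, $g_1=x^n$, $g_2=y^n$, and $t'$ a power of $\tau$. On the factors $p'\ne p$ use the free module, with $g_1=g_2=1$.

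Condition (H3) follows from (8), because a power of each $b_i'$ lies in $(g_1,g_2,\tau)$. We can take $\kappa=1/(2s)$, so $\delta_*$ is independent of $\epsilon$.

At $\sigma=1$ we have positivity by Step 1. Apply Proposition 5 with $\sigma$ running from $1$ to $0$. It shows that $P_0[\tau^{-1}]$ is positive on
$$1_p\mathcal V_2^0\cap\mathcal M_\xi[0,\rho^3].\tag{10}$$

The elements $x/\nu$ and $y/\nu$ generate a copy of $A_1$. By homogeneity, $P_0[\tau^{-1}]$ is obtained by extension of scalars from the $A_1$-module
$$\mathsf P=\operatorname{coker}\mathbf m_0(x/\nu,y/\nu).$$
This module has a good filtration with $\operatorname{gr}\mathsf P=\mathfrak a_0$. It is therefore torsion-free of rank one, hence projective. It is not free, since the symbol of a generator would generate $\mathfrak a_0$.

By Lemma 3, it remains to find a copy of $\mathcal F$ inside (10).

**Step 4: construct a vacuum at $p$.** Take $\chi_1\in\mathbb O$. The completion of $A_h$ at $\chi_1$ is a product over the points of $\widetilde{\mathbb O}$ above $\chi_1$. By Lemma 2, the factor at some point $\tilde\chi_1$ acts nontrivially. So there are $\delta_1>0$ and a unit vector $v_1$ satisfying (2) at $\chi_1$ with exponent $\delta_1$, such that
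$$\|(a-\bar a(\tilde\chi_1))v_1\|\lesssim h^{\delta_1}\qquad(a\in A_h).$$

Since $\tilde\xi(\eta)$ is algebraic, there is $\mathsf g\in G$ with $\mathsf g\tilde\chi_1=\tilde\xi$ and $\|\mathsf g^{\pm1}\|\le\eta^{-C}$, for a fixed $C$. For small $\epsilon$, the vector $v=\pi(\mathsf g)v_1$ satisfies (2) at $\xi$ with exponent $\delta_1/2$. For any prescribed finite set of elements $a$, it also satisfies $\|(a-\bar a(\tilde\xi))v\|\lesssim h^{\delta_1/2}$.

For each $p'\ne p$, choose $a$ in (7) with $\bar b(p')\ne\bar b(p)$. By (7) and (9), $a$ acts on $1_{p'}v$ as $\eta^n\bar b(p')$, up to a fixed positive power of $h$. It acts on $v$ as $\eta^n\bar b(p)$, up to such a power. So for small $\epsilon$, $\|1_{p'}v\|$ is bounded by a fixed positive power of $h$.

Enlarge the list of the $\alpha_j$ by $y+x^*$ and $x-y^*$, taken in the factor at $p$. Put
$$H'=\sum\alpha_j^*\alpha_j+(1-1_p).$$
We have shown, using (9), that $\langle H'v,v\rangle\le h^{\delta_2}$, with $\delta_2>0$ independent of small $\epsilon$. By (8), $H'\ge\rho^{C'}$ on $\mathcal M_\xi[\rho^8,\rho^4]$ for a fixed $C'$, when $\delta$ is small.

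Choose $\delta$ small, and then $\epsilon$ small enough that $\delta_0<\delta$. Lemma 4, with $\rho^4$ in place of $\rho$, applies to a lowest eigenvector $w$ of the compression of $H'$. Its eigenvalue is less than $1$, so $w=1_pw$. Each $\alpha_j$ would lower the eigenvalue, so each $\alpha_j$ kills $w$.

Thus $w$ generates a copy of $\mathcal F$ under $x/\nu$, $y/\nu$ and their adjoints. By Lemma 1 this copy lies in (10). So $\mathsf P$ is positive on $\mathcal F$, contradicting Lemma 3. ∎

## 8. Proofs of the main theorems

**Proof of Theorem A(2).** Let $\mathcal D$ be the $h$-adic microlocalization of $A_h$ to $\mathbb O$. By (F2), $\mathcal D/h$ is the direct image of $\mathcal O_{\widetilde{\mathbb O}}$.

Suppose inductively that every function on $\widetilde{\mathbb O}$ lifts modulo $h^n$. The obstruction to lifting one step further is then a well-defined, $G$-equivariant, $S(\mathfrak g)$-linear map
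$$o_n:\mathbb C[\widetilde{\mathbb O}]\to H^1(\widetilde{\mathbb O},\mathcal O).$$
Its Čech description is compatible with completion at a point $\chi$ of a codimension two orbit. After this completion all functions lift, by (F1) and Proposition 8. So the image of $o_n$ is supported in codimension greater than two.

On the Cohen–Macaulay variety $\operatorname{Spec}\mathbb C[\widetilde{\mathbb O}]$, the module $H^1(\widetilde{\mathbb O},\mathcal O)$ is the second local cohomology along the boundary, and the lower local cohomology vanishes. Its submodule supported on a closed set $Z$ of codimension greater than two is therefore $H^2_Z(\mathcal O)=0$. Hence $o_n=0$.

It follows that $\Gamma(\mathcal D)/h=\mathbb C[\widetilde{\mathbb O}]$. Take the $\mathbb C^\times$-finite part of $\Gamma(\mathcal D)$ and set $h=1$. This is a Hamiltonian quantization of $\mathbb C[\widetilde{\mathbb O}]$ containing $A$, so it is some $\mathcal A_\lambda$. The statement about support is (F2). ∎

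**Proof of Theorem B.**

(1) The infinitesimal character of $I_\lambda(\widetilde{\mathbb O})$ is computed in [LMM, §8.1]. If $L=G$, then $\lambda=0$ and $I=I_0(\widetilde{\mathbb O})$.

The invariant Hermitian form identifies the right annihilator with the conjugate of $I$ under the compact real structure [LMM, §10.1]. So the right annihilator also comes from a quantization of a birationally rigid cover of $\mathbb O$. Such covers have no leaves of codimension two, so they all give the same unipotent ideal [LMM, §§6.5, 7.6]. Thus $\pi$ is unipotent.

(2) Every cover of a rigid orbit is birationally rigid, so (1) applies. The converse is [DM, Theorem 5.25]. Unipotent ideals are maximal [MM], so the parametrization is given by [LMM, §6.6].

(3) A spherical irreducible bimodule is generated by an $\operatorname{ad}\mathfrak g$-invariant vector. It is therefore $U/I$, and $I$ is maximal. The bimodule $\mathcal A_\lambda/A$ has smaller associated variety, so its annihilator properly contains $I$. Hence it is zero, and the bimodule of $\pi$ is $\mathcal A_\lambda$. This gives the $K$-types.

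The unipotent ideal for $L$ is maximal [MM], so $\mathcal A_L$ is simple [LMM, §6.3]. Under these maximality hypotheses, geometric induction agrees with ordinary parabolic induction [LMM, Appendix A]. Thus $\pi$ is induced from $\mathcal A_L\otimes\lambda$.

Parabolic induction is exact and kills no nonzero bimodule. Since $\pi$ is irreducible, $\mathcal A_L$ is irreducible as a $U(\mathfrak l)$-bimodule. It is the required spherical unipotent representation. ∎
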